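\documentclass[12pt]{amsart}
\usepackage{amssymb}
\usepackage[T1]{fontenc}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\E}{\mathbb E}
\newcommand{\OO}{\mathcal O}
\newcommand{\LL}{\mathcal L}
\newcommand{\KK}{\mathcal K}
\newcommand{\sg}{\mathfrak s}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fb}{\mathfrak b}
\newcommand{\ff}{\mathfrak f}
\newcommand{\fp}{\mathfrak p}
\newcommand{\Nm}{\mathrm N}
\newcommand{\ve}{\varepsilon}
\newcommand{\ls}{\leqslant}
\newcommand{\gs}{\geqslant}

\begin{document}

\title[Four squares with three linear restrictions]{On sums of four squares with three arbitrary linear restrictions}
\author{Claude}
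\date{Autonomous unpublished manuscript}

\begin{abstract}
The 1-3-5 theorem refines Lagrange's theorem by restricting the value of one linear form. We determine how many independent linear forms can always be restricted at once to arbitrary sets of positive density that are equidistributed in arithmetic progressions. The answer is three.
(i) Let $Q$ be a positive definite integral quaternary quadratic form, let $L_1,L_2,L_3$ be independent integral linear forms, and let $A_1,A_2,A_3$ be such sets, with densities $\delta_1,\delta_2,\delta_3$. For every large $n$ that is primitively represented everywhere locally, a proportion $\delta_1\delta_2\delta_3+o(1)$ of the solutions of $Q(x)=n$ satisfy $L_i(x)\in A_i$ for all $i$.
(ii) For four forms this fails, already for sums of four squares. Four restrictions can still be met when two of the densities have sum greater than $1$, and the constant $1$ is sharp.
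\end{abstract}

\maketitle

\section{Introduction}

By Lagrange's theorem, every element of $\N=\{0,1,2,\ldots\}$ is a sum of four squares. Z.-W. Sun \cite{S17,S19} began a systematic study of the conditions that can be imposed on linear forms in the four variables. His best known conjecture is now a theorem.
\medskip

\noindent{\bf 1-3-5 Theorem.} For each $n\in\N$, the equation $n=x^2+y^2+z^2+w^2$ has a solution in $\N^4$ at which $x+3y+5z$ is a square.
\medskip

H.-L. Wu and Z.-W. Sun \cite{WS} proved the version over $\Z$ for large $n$ with $16\nmid n$, and treated several weighted sums of four squares with one linear restriction. The full statement is due to A. Machiavelo and N. Tsopanidis \cite{MT}, together with the computation in \cite{MRT}.

The method of \cite{WS} fixes the value of the linear form and so reaches a ternary quadratic form. Fixing two linear forms leaves a binary form, and fixing three leaves a single square, so several simultaneous restrictions need other ideas. The known results mostly concern special sets and the coordinates of a diagonal form. G. Greaves \cite{Gr} and V. A. Plaksin \cite{Pl} made two variables in Lagrange's equation prime, and J. Br\"udern and \'E. Fouvry \cite{BF} made all four almost prime. Very recently Y.-C. Sun \cite{SY} obtained two primes and two almost primes, and B. Green and S. Peluse \cite{GP} obtained four primes. The last two papers give no asymptotic formula, and the argument of \cite{GP} uses the splitting of the form into two orthogonal binary forms. A result with $x$ and $x+24y$ both squares is announced in \cite{He}. As for arbitrary sets, R. Guria, P. Sharma and S. Singh \cite{GSS} counted the zeros of a quaternary form with an arbitrary weight on one variable.

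Here we treat an arbitrary positive definite quaternary form, three arbitrary independent linear forms and three arbitrary sets of positive density. We obtain an asymptotic formula for each large $n$, and we show that the number three is best possible.

Fix a positive definite integral quadratic form $Q$ in four variables, and put
$$S(n)=\{x\in\Z^4:\ Q(x)=n\},\qquad r(n)=\#S(n).$$
Call a positive integer $n$ {\it admissible} if $Q$ represents it primitively over $\Z_p$ for every prime $p$. For the sum of four squares this means that $8\nmid n$. Let $\sigma$ be the probability measure on the ellipsoid $Q=1$ that is invariant under the real orthogonal group of $Q$.

Throughout, $n$ tends to infinity along a sequence of admissible integers, and the sets and weights below may depend on $n$. A function $f:\Z\to\C$ with $|f|\ls1$ is {\it aperiodic} if
$$\sum_{\substack{\alpha\sqrt n<t\ls\beta\sqrt n\\ t\equiv a\ ({\rm mod}\ d)}}f(t)=o(\sqrt n)$$
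for all fixed reals $\alpha<\beta$ and all fixed integers $a$ and $d\gs1$. A set $A\subseteq\Z$ is {\it equidistributed with density $\delta$} if $1_A-\delta$ is aperiodic. No rate of convergence is required, and nothing is assumed about exponential sums at irrational points or about Gowers norms. For $q\gs1$, let $f^{[q]}(t)$ be the mean of $f$ over the {\it cell} of $t$, which is the set
$$\{t'\in\Z:\ t'\equiv t\ ({\rm mod}\ q),\ \lfloor qt'/\sqrt n\rfloor=\lfloor qt/\sqrt n\rfloor\}.$$

\begin{theorem}\label{Th1.1}
Fix linearly independent integral linear forms $L_1,L_2,L_3$ in four variables, and a Borel set $\Omega\subseteq\R^4$ whose boundary has $\sigma$-measure zero. Put $S_\Omega(n)=S(n)\cap\sqrt n\,\Omega$.

{\rm (i)} If $A_1,A_2,A_3$ are equidistributed with densities $\delta_1,\delta_2,\delta_3$, then
$$\#\{x\in S_\Omega(n):\ L_i(x)\in A_i\ \text{for}\ i=1,2,3\}=\big(\delta_1\delta_2\delta_3\,\sigma(\Omega)+o(1)\big)r(n).$$

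{\rm (ii)} If $f$ is aperiodic and $G:\Z^2\to\C$ is any function with $|G|\ls1$, then
$$\sum_{x\in S_\Omega(n)}f(L_1(x))\,G(L_2(x),L_3(x))=o(r(n)).$$

{\rm (iii)} For each $\ve>0$ there is a positive integer $q$ such that, for all large admissible $n$ and all $f_1,f_2,f_3:\Z\to\C$ with $|f_i|\ls1$,
$$\bigg|\sum_{x\in S_\Omega(n)}\bigg(\prod_{i=1}^3f_i(L_i(x))-\prod_{i=1}^3f_i^{[q]}(L_i(x))\bigg)\bigg|\ls\ve\, r(n).$$
\end{theorem}

The sum of the second product in (iii) is given by local densities (Lemma \ref{Lem2.1}). Thus (iii) is an asymptotic formula for three completely arbitrary bounded weights.

\begin{remark}
The proof reduces three linear forms to two by rational rotations that fix $L_2$ and $L_3$. Averaging over such rotations is the main idea of \cite{GP} and \cite{SY}. We combine it with a Tur\'an--Kubilius argument in the manner of K\'atai \cite{Ka} and Frantzikinakis and Host \cite{FH}. The two forms that result are in general not orthogonal. For them we adapt the division of divisors into three ranges due to Hooley \cite{Ho}; compare the work on prime variables in \cite{Pl}.
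\end{remark}

\begin{theorem}\label{Th1.2}
{\rm (i)} Let $L_1,\ldots,L_4$ be integral linear forms such that each of the triples $L_1,L_2,L_3$ and $L_1,L_2,L_4$ is linearly independent. Let $\Omega$ be as above, and let $A_1,\ldots,A_4$ be equidistributed with densities $\delta_1,\ldots,\delta_4$. Then at least
$$\big(\delta_1\delta_2(\delta_3+\delta_4-1)\sigma(\Omega)+o(1)\big)r(n)$$
points $x\in S_\Omega(n)$ satisfy $L_i(x)\in A_i$ for $i=1,\ldots,4$.

{\rm (ii)} Let $\delta_1,\ldots,\delta_4$ be positive numbers with sum less than $1$. There are equidistributed sets $A_1,\ldots,A_4$ with these densities, independent of $n$, such that a positive proportion of the odd positive integers are not of the form $x_1^2+x_2^2+x_3^2+x_4^2$ with $x_i\in A_i$.

{\rm (iii)} Let $\ve>0$ and $\theta>1/(2\sqrt e)=0.3032\ldots$. Every large admissible $n$ has $\gg r(n)$ representations $n=Q(x_1,x_2,x_3,x_4)$ in positive integers such that the prime factors of $x_1x_2$ are at most $n^\ve$ and those of $x_3x_4$ are at most $n^\theta$.
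\end{theorem}

\begin{remark}
By (ii), Theorem \ref{Th1.1}(i) does not extend to four forms, and the constant $1$ in the sufficient condition $\delta_3+\delta_4>1$ cannot be lowered. For the sum of four squares, Blomer, Br\"udern and Dietmann \cite{BBD} found $\gg r(n)$ representations with all prime factors at most $n^\theta$ when $\theta>\frac12e^{-1/3}=0.358\ldots$, and at least one when $\theta>365/1184=0.308\ldots$.
\end{remark}

For example, let $A$ be equidistributed with positive density. Then every large $n$ with $8\nmid n$ equals $x^2+y^2+z^2+w^2$ for some $x,y,z,w\in\N$ such that $x$, $y$ and $x+3y+5z$ all lie in $A$. If the density exceeds $1/2$, we may require $z\in A$ as well. Theorem \ref{Th1.1}(i) also shows that the Liouville function at $|L_1(x)|,|L_2(x)|,|L_3(x)|$ takes each of the eight sign patterns on a proportion $1/8+o(1)$ of $S(n)$.

Our results give no rate of convergence. They do not cover sets of density zero, such as the squares or the primes, so they do not contain the theorems quoted above. We also leave open whether four linear forms in general position behave independently.

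Section 2 lists the known results that we use. Theorem \ref{Th1.1} is proved in Section 3, and Theorem \ref{Th1.2} in Section 4.

\section{Some preparations}

Put $X=\sqrt n$, $\LL=\log\log n$ and $e(t)=e^{2\pi it}$, and write $\E$ for the average over $x\in S(n)$. As usual, $\tau(m)$ and $\omega(m)$ count the divisors and the prime divisors of $m$, and $c_k(m)$ is the Ramanujan sum. Haar measures on $\Z_p$ and on $\widehat\Z=\prod_p\Z_p$ have mass $1$. Implied constants may depend on anything that does not vary with $n$.

Let $D$ be the determinant of the Hessian matrix of $Q$. Set $s_p=1+(\frac Dp)p^{-1}$ if $p\mid n$, and $s_p=1$ otherwise. Then
$$\sg(n):=\prod_ps_p\gg\LL^{-1}.$$
For a compact open set $B\subseteq\Z_p^4$, define the local density
$$\mu_p(B)=\lim_{j\to\infty}p^j\,{\rm vol}\{x\in B:\ Q(x)\equiv n\ ({\rm mod}\ p^j)\}.$$
The first lemma is the classical outcome of Kloosterman's method; see Malyshev \cite{Ma}, and \cite{HB} for a modern form of the method.

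\begin{lemma}\label{Lem2.1}
For admissible $n$ we have $\mu_p(\Z_p^4)\asymp1$ uniformly in $n$ and $p$, and $r(n)\asymp n\sg(n)$ once $n$ is large. For fixed $q\gs1$, fixed $b\in\Z^4$ and a fixed continuous function $\varphi$ on $\R^4$,
$$\E\big[\varphi(x/X)\,1_{x\equiv b\ ({\rm mod}\ q)}\big]=\int\varphi\,d\sigma\ \prod_{p\mid q}\frac{\mu_p(b+q\Z_p^4)}{\mu_p(\Z_p^4)}+o(1).$$
\end{lemma}

Next we need the bound of Nair and Tenenbaum \cite{NT}, in the form due to Henriot \cite{Hen} that is uniform in the discriminant.

\begin{lemma}\label{Lem2.2}
Fix a real non-principal Dirichlet character $\chi'$. Let $F\gs0$ be an arithmetic function with $F(kl)\ls\tau(k)^2F(l)$ whenever $(k,l)=1$. Uniformly in $F$, and in integers $N\gs100$ and $1\ls b\ls N^{2/3}$,
$$\sum_{1\ls m<N/b}F(m)\,(1*\chi')(N-bm)\ll\tau((b,N))\,\frac{N(\log\log N)^{O(1)}}{b\log N}\sum_{m\ls N}\frac{F(m)}m.$$
\end{lemma}

\begin{remark}
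To obtain this form, put $g=(b,N)$. Let $F'$ be multiplicative, with $F'(p)=1+\chi'(p)$ for $p\nmid N$ and $F'(p^j)=j+1$ at all other prime powers. Then $(1*\chi')(gk)\ls\tau(g)F'(k)$ and $\sum_{k\ls N}F'(k)/k\ll(\log N)(\log\log N)^2$. Apply the upper bound of \cite{Hen} on dyadic intervals to $F(m_1)F'(m_2)$ and the primitive polynomials $m$ and $(N-bm)/g$. The range $m\ls N^{1/10}$ is estimated trivially, and the primes dividing $bN$ contribute at most $\prod_{p\mid bN}(1+1/p)^{O(1)}$.
\end{remark}

For a Dirichlet character $\chi$, let
$$\Delta(m,\chi)=\sup_{0<u\ls v\ls eu}\bigg|\sum_{d\mid m,\ u<d\ls v}\chi(d)\bigg|.$$
Clearly $\Delta(kl,\chi)\ls\tau(k)\Delta(l,\chi)$ when $(k,l)=1$.

\begin{lemma}\label{Lem2.3}
{\rm (de la Bret\`eche and Tenenbaum \cite{BT})} If $\chi$ is real and non-principal, then $\sum_{m\ls y}\Delta(m,\chi)^2\ll_{\chi,\ve}y(\log y)^\ve$ for all $y\gs2$ and $\ve>0$.
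\end{lemma}

The last lemma collects standard facts. Parts (i) and (ii) go back to Hecke \cite{Hec}, and (iii) follows from Hilbert's Theorem 90 for id\`ele classes.

\begin{lemma}\label{Lem2.4}
Let $K\subset\C$ be an imaginary quadratic field with ring of integers $\OO_K$ and norm $\Nm$. Let $M$ be a positive multiple of its discriminant, and let $\psi$ be a ray class character modulo $M$.

{\rm (i)} For each $\eta>0$, the sum of $1/\Nm\pi$ diverges, where $\pi$ runs over the elements of $1+M\OO_K$ with prime norm and $|\arg\pi|<\eta$.

{\rm (ii)} If $\psi\ne1$, then $\sum_{\Nm\fp\ls y}\psi(\fp)/\Nm\fp=O(1)$.

{\rm (iii)} Call $\psi$ {\rm invariant} if $\psi(\bar\fb)=\psi(\fb)$ for all ideals $\fb$ prime to $M$. In that case $\psi(\fb)=\vartheta(\Nm\fb)$ for a Dirichlet character $\vartheta$ modulo a power of $M$.
\end{lemma}

\section{Proof of Theorem \ref{Th1.1}}

The three lemmas of this section concern two linear forms. Fix a sublattice $\Gamma\subseteq\Z^4$ of finite index, and linearly independent rational linear forms $L,L'$ that take integer values on $\Gamma$. Put $Z=\ker L\cap\ker L'\subset\Q^4$, and let $U$ be its orthogonal complement with respect to $Q$. Each $x\in\Q^4$ can be written uniquely as
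$$x=\iota(u)+z,\qquad u=(u_1,u_2)=(L(x),L'(x)),\quad z\in Z,$$
where $\iota:\Q^2\to U$ is a linear isomorphism. Put $Q_0(u)=Q(\iota(u))$.

Identify $Z$ with an imaginary quadratic field $K$ in such a way that $Q(z)=c\,\Nm z$ for a rational $c>0$, and the projection of $\Z^4$ to $Z$ lies in $\OO_K$. Then
$$Q(x)=Q_0(u)+c\,\Nm z.$$
Let $K'$ be the field attached to $U$ in the same way, and let $\chi,\chi'$ be the quadratic characters of $K,K'$.

Choose a positive integer $M_0$ such that $\iota(M_0\Z^2)+M_0\OO_K\subseteq\Gamma$. We also take $M_0$ divisible by $2D$ and by the discriminants of $K$ and $K'$, and such that $c$, the discriminant of $Q_0$ and the nonzero coefficients of $Q_0$ are units of $\Z[1/M_0]$. Then $\chi(p)\chi'(p)=(\frac Dp)$ for $p\nmid M_0$. Let $\chi_0$ be the character modulo $M_0$ induced by $\chi$. For $(d,M_0)=1$, the relation $d\mid n-Q_0(u)$ is understood in $\Z[1/M_0]$. Finally, set
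$$R=(\log X)^{30},\qquad Y=X/R^7.$$

\begin{lemma}\label{Lem3.1}
Let $I$ and $I'$ be sets of the form $\Z\cap(\alpha X,\beta X]$, each with fixed $\alpha<\beta$. Let $f$ be aperiodic and supported on $I$, and let $g$ be supported on $I'$ with $|g|\ls1$. Then
$$\KK(f,g):=\sum_{d\ls Y}\chi_0(d)\sum_{\substack{u\in\Z^2\\ d\mid n-Q_0(u)}}f(u_1)g(u_2)=o(n\sg(n)).$$
\end{lemma}

\begin{proof}
All moduli $d,k$ below are prime to $M_0$. Let $p\nmid M_0$. On completing the square, we see that if one of $u_1,u_2$ is fixed, then $Q_0(u)\equiv n\ ({\rm mod}\ p^j)$ has at most $2p^{\lfloor j/2\rfloor}$ solutions in the other. Put
$$\nu(d)=\prod_{p^j\|d}2p^{\lfloor j/2\rfloor}.$$
For $p\nmid a$, the mean of $e(aQ_0(u)/p^j)$ over $\Z_p^2$ is $\chi'(p)^jp^{-j}$. If an additive character of $\Z_p^2$ is inserted, the mean has absolute value at most $p^{-j}$. In particular,
\begin{equation}\label{3.1}
\int_{\Z_p^2}c_{p^j}(n-Q_0(u))\,du=\chi'(p)^jp^{-j}c_{p^j}(n).
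\end{equation}
Since $1_{d\mid m}=d^{-1}\sum_{k\mid d}c_k(m)$, it follows that the $u$ with $d\mid n-Q_0(u)$ have density at most $\tau(d)/d$.

Write $\widehat f(\xi)=\sum_tf(t)e(-\xi t)$. Let $\mathcal F$ be the set of $\xi\in\Q/\Z$ with denominator at most $R$, and put
$$a(\xi)=\frac{\widehat f(\xi)}{\#I},\qquad f^*(t)=\sum_{\xi\in\mathcal F}a(\xi)e(\xi t),\qquad f^\sharp=1_If^*,\qquad f^\flat=f-f^\sharp.$$
The large sieve \cite[Theorem 7.7]{IK} gives $\sum|a(\xi)|^2\ll1$, whence $\sum|a(\xi)|\ll R$. Distinct points of $\mathcal F$ are at least $R^{-2}$ apart. Therefore $f^\sharp$ and $f^\flat$ are $O(R)$ pointwise and have squared $\ell^2$-norm $O(X)$, and $\widehat{f^\flat}(\xi)\ll R^3$ for $\xi\in\mathcal F$. Define $g^*,g^\sharp,g^\flat$ likewise, using $I'$. Then
$$\KK(f,g)=\KK(f^\flat,g)+\KK(f^\sharp,g^\flat)+\KK(f^\sharp,g^\sharp).$$

{\it Step} 1. {\it The first two terms.}
Let $(h,h')$ be $(f^\flat,g)$ or $(f^\sharp,g^\flat)$. The moduli with $\nu(d)>R^6$ contribute to $\KK(h,h')$ an amount
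$$\ll R^2X^2\sum_{d\ls Y}\frac{\tau(d)}d\Big(\frac{\nu(d)}{R^6}\Big)^{1/2}\ll\frac{X^2(\log X)^3}R.$$
Let $V_h(k)$ be the sum of $|\widehat h(\xi)|^2$ over the $\xi\in\Q/\Z$ with denominator exactly $k$. By Schur's test and Parseval's identity modulo $d$,
$$\bigg|\sum_{d\mid n-Q_0(u)}h(u_1)h'(u_2)\bigg|\ls\frac{\nu(d)}d\bigg(\sum_{k\mid d}V_h(k)\bigg)^{1/2}\bigg(\sum_{k\mid d}V_{h'}(k)\bigg)^{1/2}.$$
So by the Cauchy--Schwarz inequality the other moduli contribute at most $(\Sigma_h\Sigma_{h'})^{1/2}$, where
$$\Sigma_h=\sum_{k\ls Y}w(k)V_h(k),\qquad w(k)=\sum_{\substack{d\ls Y,\ k\mid d\\ \nu(d)\ls R^6}}\frac{\nu(d)}d.$$
For odd $p$ we have $\sum_{i\gs1}\nu(p^i)p^{-i}=4/(p-1)$, and $\sum_{i\gs j}\nu(p^i)p^{-i}\ls6p^{-j/2}$ for $j\gs1$. Hence
$$w(k)\ll(\log X)^4\min(k^{-1/3},R^6/k).$$
The large sieve gives $\sum_{k\ls y}V_h(k)\ll(X+y^2)X$. Thus the range $\sqrt X<k\ls Y$ contributes $\ll(\log X)^4R^6XY$ to $\Sigma_h$, and the range $R<k\ls\sqrt X$ contributes $\ll(\log X)^4R^{-1/3}X^2$. The range $k\ls R$ contributes $\ll(\log X)^4X^2$ in general, and $\ll(\log X)^4R^8$ for the functions $f^\flat$ and $g^\flat$. The same bounds hold for $\Sigma_{h'}$. Therefore
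$$\KK(h,h')\ll(\log X)^4R^{-1/6}X^2=X^2/\log X=o(n\sg(n)).$$

{\it Step} 2. {\it The third term as a singular series.}
Let $\xi,\xi'\in\mathcal F$. The function $e(\xi u_1+\xi'u_2)1_{d\mid n-Q_0(u)}$ has a period at most $dR^2$ in each variable. So its sum over $I\times I'$ is $\#I\,\#I'$ times its mean, plus $O(XR^2\tau(d))$. In $\KK(f^\sharp,g^\sharp)$ these errors add up to $O(R^4XY\log X)$. Expanding $1_{d\mid m}$ in Ramanujan sums, we get
$$\KK(f^\sharp,g^\sharp)=\#I\,\#I'\sum_{k\ls Y}\frac{\chi_0(k)\gamma_k}k\Big(L(1,\chi_0)+O\Big(\frac kY\Big)\Big)+O\Big(\frac{X^2}R\Big),$$
where
$$\gamma_k=\int_{\widehat\Z^2}f^*(u_1)g^*(u_2)\,c_k(n-Q_0(u))\,du.$$
For a single pair of frequencies $\xi,\xi'$, the corresponding integral factors over the primes. Write $k=k_1k_2$, where $k_2$ is the largest divisor of $k$ prime to the denominators of $\xi$ and $\xi'$. By the Gauss sum bound and \eqref{3.1}, this integral has absolute value at most $(k_2,n)/k_2$. It follows that $\sum_k|\gamma_k|k^{-1/2}\ll n^\ve$ for every $\ve>0$. Hence
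\begin{equation}\label{3.2}
\KK(f^\sharp,g^\sharp)=\#I\,\#I'\,L(1,\chi_0)\,\mathfrak S+O\Big(\frac{X^2}R\Big),\qquad\mathfrak S=\sum_{k\gs1}\frac{\chi_0(k)\gamma_k}k.
\end{equation}

{\it Step} 3. {\it The singular series is small.}
For $p\nmid M_0$, define
$$H_p(u)=\sum_{j\gs0}\frac{\chi(p)^j}{p^j}c_{p^j}(n-Q_0(u))=\Big(1-\frac{\chi(p)}p\Big)\sum_{j\gs0}\chi(p)^j1_{p^j\mid n-Q_0(u)}.$$
For $p\mid M_0$ put $H_p=1$. Let $m_p$ be the mean of $H_p$ over $\Z_p^2$, and let $T_p$ be the operator on $L^2(\Z_p)$ given by $T_ph(u_2)=\int H_p(u_1,u_2)h(u_1)\,du_1$. The functions $f^*$ and $g^*$ are functions on $\prod_{p\ls R}\Z_p$ with $L^2$-norm $O(1)$, and
\begin{equation}\label{3.3}
\mathfrak S=\prod_{p>R}m_p\cdot\int g^*\cdot\Big(\bigotimes_{p\ls R}T_p\Big)f^*.
\end{equation}

By \eqref{3.1}, $m_p=s_p+O(p^{-2})$. By Schur's test, the operator with kernel $1_{p^j\mid n-Q_0(u)}$ has norm at most $2p^{-\lceil j/2\rceil}$. So $T_p$ differs from the projection onto the constants by an operator of norm $O(1/p)$. Split $L^2(\Z_p)$ into the constants and their orthogonal complement. One block of $T_p$ is $m_p$, and the other three have norm $O(1/p)$. Consequently
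$$\|T_p\|\ls\big(m_p^2+O(p^{-2})\big)^{1/2}=s_p\big(1+O(p^{-2})\big).$$
Moreover, for $i\gs1$ the kernels with $j<i$ annihilate the characters of order $p^i$. So $T_p$ has norm $O(p^{-\lceil i/2\rceil})$ on the span of those characters.

Fix a positive integer $l$. If the denominator of $\xi\in\mathcal F$ does not divide $l!$, then it is exactly divisible by some prime power $p^i>l$; assign one such prime power to $\xi$. This splits $f^*$ into mutually orthogonal pieces, one for each $p^i>l$ and one for the remaining frequencies. Apply the above bounds to each piece in \eqref{3.3}, and then the Cauchy--Schwarz inequality. We obtain, with a constant independent of $l$,
$$\frac{|\mathfrak S|}{\sg(n)}\ll\bigg(\sum_{l!\,\xi=0}|a(\xi)|^2\bigg)^{1/2}+\bigg(\sum_{p^i>l}p^{-2\lceil i/2\rceil}\bigg)^{1/2}.$$
The first term tends to $0$ as $n\to\infty$, because $f$ is aperiodic. The second tends to $0$ as $l\to\infty$. Thus $\mathfrak S=o(\sg(n))$, and the lemma follows from \eqref{3.2}.
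\end{proof}

For a ray class character $\psi$ of $K$ modulo a power of $M_0$, let $\lambda_\psi(m)$ be the sum of $\psi(\fb)$ over the integral ideals $\fb$ of norm $m$ that are prime to $M_0$. Also put
$$\Theta(m)=\sum_{d\mid m,\ Y<d<m/Y}\chi(d).$$

\begin{lemma}\label{Lem3.2}
Fix a rational $c_0>0$, and a character $\psi$ as above that is not invariant. Put $m(u)=(n-Q_0(u))/c_0$, and let $u$ run over the points of $\Z^2$ at which $m(u)$ is a positive integer. Then
$$\sum_u|\lambda_\psi(m(u))|+\sum_u|\Theta(m(u))|\ll n(\log n)^{-1/40}.$$
\end{lemma}

\begin{proof}
The point $u=0$ contributes $O(n^\ve)$, and we omit it. Identify $U$ with $K'$ so that $Q=c'\Nm$ on $U$ and $\iota(\Z^2)\subseteq\OO_{K'}$. After scaling the identification, we may assume that $1/c'$ and $b=c_0/c'$ are integers. Put $N=n/c'$. The number of $u$ with $m(u)=m$ is then at most $6W(m)$, where $W(m)=(1*\chi')(N-bm)$. Sums involving $W(m)$ run over $1\ls m<N/b$.

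The character $\psi_1(\fb)=\psi(\fb)/\psi(\bar\fb)$ is nontrivial. If $p=\fp\bar\fp$ splits in $K$ and $p\nmid M_0$, then
$$|\lambda_\psi(p)|=|1+\psi_1(\fp)|\ls1+\tfrac14|1+\psi_1(\fp)|^2=\tfrac32+\tfrac14\big(\psi_1(\fp)+\psi_1(\bar\fp)\big).$$
If $p$ is inert, then $\lambda_\psi(p)=0$. By Lemma \ref{Lem2.4}(ii), $\sum_{p\ls N}|\lambda_\psi(p)|/p\ls\frac34\LL+O(1)$. As $|\lambda_\psi|$ is multiplicative and at most $\tau$, Lemma \ref{Lem2.2} gives
$$\sum_mW(m)|\lambda_\psi(m)|\ll n\LL^{O(1)}(\log n)^{-1/4}.$$

For $m\ll n$ we have $m/Y^2\ll R^{14}$, and so $|\Theta(m)|\ll\LL\Delta(m,\chi)$. By Lemmas \ref{Lem2.2} and \ref{Lem2.3},
\begin{equation}\label{3.4}
\sum_mW(m)\Theta(m)^2\ll n(\log n)^\ve\quad\text{for every }\ve>0.
\end{equation}
If $\Theta(m)\ne0$, then $m$ has a divisor in $(Y,\sqrt N]$. According as $\omega(m)$ exceeds $3\LL/2$ or not, we find that
$$1_{\Theta(m)\ne0}\ls(3/2)^{\omega(m)-3\LL/2}+(3/4)^{\omega(m)-3\LL/2}\sum_{d\mid m,\ Y<d\ls\sqrt N}1.$$
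Multiply by $W(m)$ and sum over $m$. By Lemma \ref{Lem2.2}, the first term on the right gives
$$\ll n\LL^{O(1)}(\log n)^{\frac12-\frac32\log\frac32}\ll n(\log n)^{-1/15}.$$
In the second term write $m=dl$. Then $\omega(m)=\omega(d)+\omega_d(l)$, where $\omega_d(l)$ counts the prime divisors of $l$ that do not divide $d$. Apply Lemma \ref{Lem2.2} with $bd$ in place of $b$ and with $F(l)=(3/4)^{\omega_d(l)}$. This term then gives
$$\ll n\LL^{O(1)}(\log n)^{\frac32\log\frac43-\frac14}\sum_{Y<d\ls\sqrt N}\frac{(3/4)^{\omega(d)}\tau((d,N))}d.$$
The range of $d$ is covered by $O(\LL)$ dyadic intervals. By the standard bound for non-negative multiplicative functions \cite[Theorem 01]{HT}, each contributes $\ll\LL^{O(1)}(\log n)^{-1/4}$ to the last sum. Since $\frac32\log\frac43-\frac12<-\frac1{15}$, we conclude that
$$\sum_mW(m)1_{\Theta(m)\ne0}\ll n(\log n)^{-1/15}.$$
Combining this with \eqref{3.4} by the Cauchy--Schwarz inequality proves the lemma.
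\end{proof}

\begin{lemma}\label{Lem3.3}
If $f$ is aperiodic and $|g|\ls1$, then
$$\sum_{x\in S(n)\cap\Gamma}f(L(x))\,g(L'(x))=o(r(n)).$$
\end{lemma}

\begin{proof}
Fix $\ve>0$, and let $M=M_0^j$ with $j\gs1$. The lattice $\Gamma$ is a finite union of classes
\begin{equation}\label{3.5}
\{\iota(u)+z:\ u\in u_0+M\Z^2,\ z\in z_0+M\OO_K\},
\end{equation}
with $u_0\in\Z^2$ and $z_0\in\OO_K$. Call such a class {\it regular} if $v_\fp(z_0)<v_\fp(M)$ for every prime ideal $\fp\mid M$.

On an irregular class, $p^j\mid\Nm z$ for some $p\mid M_0$. The lattice $\Z_p^4$ lies in the orthogonal sum of its projections to $Z\otimes\Q_p$ and $U\otimes\Q_p$. The form $Q$ carries the Haar measures of these two binary lattices to measures on $\Q_p$ with compactly supported densities $\kappa,\kappa'$. Both densities are $O(1+|v_p(t)|)$, and so are square integrable. Hence
$$\mu_p(\{x\in\Z_p^4:\ p^j\mid\Nm z\})\ll\int_{cp^j\Z_p}\kappa(t)\kappa'(n-t)\,dt,$$
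with a constant independent of $j$. By the Cauchy--Schwarz inequality, this tends to $0$ as $j\to\infty$, uniformly in $n$. By Lemma \ref{Lem2.1}, we may fix $j$ so that for large $n$ the irregular classes contain at most $\ve r(n)$ points of $S(n)$.

Lemma \ref{Lem2.1} also provides finitely many disjoint rectangles $(\alpha,\beta]\times(\alpha',\beta']$, with closures inside the ellipse $Q_0<1$, whose union contains $u/X$ for all but $\ve r(n)$ points of $S(n)$. So it suffices to show that one regular class and one rectangle contribute $o(n\sg(n))$.

For a regular class, put $\fa=(z_0,M)$, $\ff=M\fa^{-1}$ and $\fb_0=z_0\fa^{-1}$. The ideal $\ff$ has the same prime divisors as $M$, and $\fb_0$ is prime to $M$. The map $z\mapsto z\fa^{-1}$ sends $z_0+M\OO_K$ onto the set of integral ideals in the ray class of $\fb_0$ modulo $\ff$. Each fibre has $w_\ff$ elements, where $w_\ff$ is the number of units congruent to $1$ modulo $\ff$. Put $c_0=c\,\Nm\fa$, a unit of $\Z[1/M_0]$, and $m(u)=(n-Q_0(u))/c_0$. Given $u\in u_0+M\Z^2$, the number of $z$ for which $\iota(u)+z$ lies in both $S(n)$ and \eqref{3.5} is
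$$\frac{w_\ff}{h_\ff}\sum_\psi\overline{\psi(\fb_0)}\,\lambda_\psi(m(u)).$$
Here $\psi$ runs over the $h_\ff$ ray class characters modulo $\ff$, and $\lambda_\psi(m)=0$ unless $m$ is a positive integer prime to $M$.

By Lemma \ref{Lem3.2}, the characters that are not invariant contribute $o(n\sg(n))$. Let $\psi$ be invariant. Then $\lambda_\psi(m)=\vartheta(m)(1*\chi)(m)$ by Lemma \ref{Lem2.4}(iii). On our rectangle $m(u)\asymp n$, so $m(u)>Y^2$. For an integer $m>Y^2$ prime to $M$, pairing $d$ with $m/d$ gives
$$(1*\chi)(m)=(1+\chi(m))\sum_{d\mid m,\ d\ls Y}\chi_0(d)+\Theta(m).$$
The term $\Theta(m)$ contributes $o(n\sg(n))$, again by Lemma \ref{Lem3.2}.

For the other term, split $u$ into residue classes modulo a sufficiently large fixed power of $M$. On each class, $m(u)$ is either always or never an integer prime to $M$. In the former case $\vartheta(m(u))$ and $\chi(m(u))$ are constant on the class. Also, for $(d,M_0)=1$, the conditions $d\mid m(u)$ and $d\mid n-Q_0(u)$ are equivalent. What remains is therefore a sum of $O(1)$ bounded multiples of expressions $\KK(\tilde f,\tilde g)$. Here $\tilde f$ and $\tilde g$ are the restrictions of $f$ and $g$ to a residue class and an interval of the kind in Lemma \ref{Lem3.1}. Each $\tilde f$ is aperiodic, so that lemma completes the proof.
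\end{proof}

\medskip
\noindent{\it Proof of Theorem} \ref{Th1.1}(ii).
By Lemma \ref{Lem2.1} and the assumption on the boundary of $\Omega$, it suffices to show that $\E\Phi=o(1)$, where
$$\Phi(x)=\varphi(x/X)\,f(L_1(x))\,G(L_2(x),L_3(x))$$
and $\varphi:\R^4\to[0,1]$ is a fixed continuous function. Fix $0<\ve<1$.

(1) We first construct the rotations. Let $P=\ker L_2\cap\ker L_3\subset\Q^4$, and write $x_P$ for the orthogonal projection of $x$ to $P$. Identify $P$ with an imaginary quadratic field, with ring of integers $\OO$, so that $Q$ is a multiple of the norm on $P$. For nonzero $\pi\in\OO$, let $\rho_\pi$ be the linear map that multiplies by $\pi/\bar\pi$ on $P$ and is the identity on $P^\perp$. It preserves $Q$, $L_2$ and $L_3$.

Choose a positive integer $M_1$ such that $M_1\OO x_P\subseteq\Z^4$ for all $x\in\Z^4$. Take it divisible by $2D$ and by the discriminants of the fields attached to $P$ and $P^\perp$, and such that for $p\nmid M_1$,
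\begin{equation}\label{3.6}
\Z_p^4=\OO_p\oplus\big(\Z_p^4\cap(P^\perp\otimes\Q_p)\big),\qquad\text{where }\OO_p=\OO\otimes\Z_p.
\end{equation}
Let $\pi\in1+M_1\OO$ have prime norm $p$. Then $\rho_\pi$ preserves $\Z_\ell^4$ for every prime $\ell\ne p$. For $\ell\mid M_1$ this holds because $\pi/\bar\pi\in1+M_1\OO_\ell$, and for the other $\ell$ it follows from \eqref{3.6}. Hence $\rho_\pi$ is a bijection from
$$B_\pi=\{x\in S(n):\ \rho_\pi x\in\Z^4\}\quad\text{onto}\quad B'_\pi=\{x\in S(n):\ x_P\in\pi\OO_p\}.$$

Since $p\equiv1\ ({\rm mod}\ M_1)$, both summands in \eqref{3.6} are hyperbolic planes. In suitable coordinates on $\Z_p^4$ we thus have $Q=y_1y_2+y_3y_4$, and the condition $x_P\in\pi\OO_p$ reads $p\mid y_1$. Whatever $n$ is, there are at least $(p-1)^2$ solutions of $Q\equiv n$ modulo $p$ with $y_1\equiv0$ and $y_2\not\equiv0$. Each of these residue classes has $\mu_p$-measure $p^{-3}$. So by Lemma \ref{Lem2.1},
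\begin{equation}\label{3.7}
\E1_{B'_\pi}\gs C/p+o(1),
\end{equation}
where $C>0$ depends only on $Q$.

(2) Next we average over the rotations. Choose $\eta>0$ so that $|\varphi(\rho_\pi y)-\varphi(y)|\ls\ve$ whenever $Q(y)=1$ and $|\arg\pi|<\eta$. By Lemma \ref{Lem2.4}(i) and \eqref{3.7}, there is a fixed finite set $\Pi$ of elements $\pi$ as in (1), with distinct norms and $|\arg\pi|<\eta$, such that the function
$$J=\sum_{\pi\in\Pi}1_{B'_\pi}$$
has mean $\Lambda=\E J\gs\ve^{-2}$ for all large $n$. The sets $B'_\pi$ are defined by congruences modulo distinct primes, so Lemma \ref{Lem2.1} gives $\E(J-\Lambda)^2\ls\Lambda+o(1)$. Therefore
$$\E\Phi=\frac1\Lambda\E[J\Phi]+O(\ve)=\frac1\Lambda\sum_{\pi\in\Pi}\E\big[1_{B_\pi}(x)\Phi(\rho_\pi x)\big]+O(\ve).$$
Here and below the constant in $O(\ve)$ is absolute. The factor $G(L_2(x),L_3(x))$ is unchanged by $\rho_\pi$, and $\varphi(x/X)$ changes by at most $\ve$. By the Cauchy--Schwarz inequality,
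\begin{equation}\label{3.8}
|\E\Phi|\ls\frac1\Lambda\bigg(\E\bigg|\sum_{\pi\in\Pi}1_{B_\pi}(x)f(L_1(\rho_\pi x))\bigg|^2\bigg)^{1/2}+O(\ve).
\end{equation}

(3) Expand the square in \eqref{3.8}. As $\#B_\pi=\#B'_\pi$, the diagonal terms contribute at most $\Lambda$. For $\pi\ne\pi'$, put
$$L=L_1\circ\rho_\pi,\qquad L'=L_1\circ\rho_{\pi'},\qquad\Gamma=\Z^4\cap\rho_\pi^{-1}\Z^4\cap\rho_{\pi'}^{-1}\Z^4.$$
The form $L_1$ does not vanish on $P$, since $L_1,L_2,L_3$ are independent. If $L$ and $L'$ were proportional, the rotation $\rho_\pi\rho_{\pi'}^{-1}$ of $P$ would preserve a line. This would force $\pi/\bar\pi=\pm\pi'/\bar\pi'$, which is impossible because $\Nm\pi$ and $\Nm\pi'$ are distinct split primes. So Lemma \ref{Lem3.3} applies with $g=\bar f$, and the term indexed by $(\pi,\pi')$ is $o(1)$.

Since $\Pi$ is fixed, \eqref{3.8} gives $|\E\Phi|\ls\Lambda^{-1}(\Lambda+o(1))^{1/2}+O(\ve)=O(\ve)$ for large $n$. As $\ve$ is arbitrary, part (ii) follows. \qed

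\medskip
\noindent{\it Proof of Theorem} \ref{Th1.1}(i) {\it and} (iii).
We use the identity
\begin{equation}\label{3.9}
a_1a_2a_3-b_1b_2b_3=(a_1-b_1)a_2a_3+b_1(a_2-b_2)a_3+b_1b_2(a_3-b_3).
\end{equation}
For (i), take $a_i=1_{A_i}(L_i(x))$ and $b_i=\delta_i$. By (ii), with the linear forms permuted, each term on the right has sum $o(r(n))$ over $S_\Omega(n)$. By Lemma \ref{Lem2.1}, $\#S_\Omega(n)=(\sigma(\Omega)+o(1))r(n)$. This proves (i).

Suppose that (iii) fails for some $\ve$. Then there are admissible integers $n_1<n_2<\cdots$, and functions $f_1,f_2,f_3$ for each $n_k$, that violate the inequality with $q=k!$. The function $(f_i-f_i^{[q]})/2$ is bounded by $1$ and has sum zero over each cell. If $d\mid q$, then the part of a residue class modulo $d$ in $(\alpha X,\beta X]$ is a union of cells, apart from $O(X/q+1)$ integers. So $(f_i-f_i^{[q]})/2$ is aperiodic along the sequence $n_k$. Now \eqref{3.9} and (ii) give a contradiction. \qed

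\section{Proof of Theorem \ref{Th1.2}}

\noindent{\it Proof of Theorem} \ref{Th1.2}(i).
Put $a_i=1_{A_i}(L_i(x))$. Since $(1-a_3)(1-a_4)\gs0$, we have
$$a_1a_2a_3a_4\gs a_1a_2a_3+a_1a_2a_4-a_1a_2.$$
Sum over $S_\Omega(n)$ and apply Theorem \ref{Th1.1}(i) to each term on the right, taking $\Z$ as the third set in the last one. \qed

\medskip
\noindent{\it Proof of Theorem} \ref{Th1.2}(ii).
Write $\{y\}$ for the fractional part of $y$, and let $A_i$ be the set of $t\in\Z$ with $\{\sqrt2\,t^2\}<\delta_i$. By Weyl's theorem, $\sqrt2\,t^2$ is uniformly distributed modulo $1$ along every arithmetic progression. So $A_i$ is equidistributed with density $\delta_i$. Put $\delta=\delta_1+\cdots+\delta_4<1$. If $n=x_1^2+\cdots+x_4^2$ with $x_i\in A_i$, then
$$\{\sqrt2\,n\}=\sum_{i=1}^4\{\sqrt2\,x_i^2\}<\delta.$$
This inequality fails for a proportion $1-\delta$ of the odd positive integers $n$. \qed

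\medskip
\noindent{\it Proof of Theorem} \ref{Th1.2}(iii).
We may assume that $\ve,\theta\ls1/2$. For fixed $0<\beta\ls1/2$, let $A(\beta)$ be the set of nonzero integers with no prime factor greater than $n^\beta$. By the classical asymptotic formula for such integers in progressions to a fixed modulus (see \cite{Gra}), $A(\beta)$ is equidistributed with density $\varrho(1/(2\beta))>0$, where $\varrho$ is Dickman's function. Since $1/(2\sqrt e)<\theta\ls1/2$, we have
$$\varrho(1/(2\theta))=1+\log(2\theta)>1/2.$$
Apply (i) with $L_i(x)=x_i$, $A_1=A_2=A(\ve)$, $A_3=A_4=A(\theta)$ and $\Omega=(0,\infty)^4$. \qed

\end{document}
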